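\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumerate,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Hd}{\mathcal{H}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

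\begin{document}
\title{Blow-ups of differentiability spaces at almost every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at almost every point and almost every scale, the blow-ups of a doubling space with a Poincar\'e inequality carry a global linear chart in which Rademacher's theorem holds. The straight lines of this chart connect any two points, as they do in a Carnot group.

When the Poincar\'e exponent is at most $2$, we also go beyond first order. Harmonic functions are differentiable with a H\"older rate unless the analytic dimension jumps under blow-up. On the other hand, a typical blow-up has second order Taylor expansions in the mean only if it is a normed space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Cheeger \cite{cheeger} proved that Rademacher's theorem holds in every \emph{PI space}, that is, every complete doubling metric measure space with a Poincar\'e inequality. Cheeger and Kleiner \cite{ck} extended this to targets with the Radon--Nikodym property (RNP). The converse is now understood. Bate and Li \cite{bate-li} showed that differentiability of RNP valued maps forces a weak Poincar\'e inequality, and Eriksson-Bique \cite{eb} deduced that spaces with this property are countable unions of subsets of PI spaces. To know what these differentiability spaces look like on small scales, one must therefore describe the blow-ups of PI spaces.

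The model is sub-Riemannian geometry, where typical blow-ups are Carnot groups. A Carnot group projects onto its first layer, and this single map is a chart for all Lipschitz functions. Lifts of straight lines connect any two points. Harmonic functions are differentiable with a remainder much smaller than $o(r)$, but their second order expansions involve more than the chart unless the group is abelian. Le Donne \cite{ledonne} showed that Carnot groups appear whenever a doubling geodesic space has unique tangents. A general PI space need not have unique tangents or any group structure, and its dimension need not be an integer \cite{laakso,eb-ld}. Our aim is to show that a version of each of these four features survives nonetheless.

The starting point is a theorem of Cheeger, Kleiner and Schioppa \cite{cks}. At almost every point, a chart blows up to a map $\phi$ from the blow-up $Y$ onto a normed space, and in each direction the measure of $Y$ decomposes into geodesics that $\phi$ sends to straight lines. We call such a map a \emph{linear chart}. Despite the name, nothing guarantees that Lipschitz functions on $Y$ can be differentiated with respect to $\phi$, since its dimension is only a lower bound for the analytic dimension of $Y$. We say that $Y$ is \emph{exact} if it has a linear chart with respect to which every Lipschitz function is differentiable almost everywhere.

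To speak of almost every scale, we average the rescalings of $X$ about $x$ over logarithmic scales. Any limit of these averages is a probability measure on blow-ups, called a \emph{tangent distribution} at $x$.
{
\renewcommand{\thetheorem}{\ref{t:exact}}
\begin{theorem}
Let $X$ be a PI space. For almost every $x\in X$ and every tangent distribution $P$ at $x$, $P$-almost every blow-up is exact, and is its own blow-up at almost all of its points.
\end{theorem}
\addtocounter{theorem}{-1}
}

It is suggested in \cite{cks} that the lines in a blow-up might have accessibility properties like those of a Carnot group. Bate and Li proved a statement of this kind in the space itself, where curve fragments connect nearby points up to small gaps. In an exact space the statement becomes global and the gaps can be closed. Thus the following version of Chow's theorem holds at almost every scale.
{
\renewcommand{\thetheorem}{\ref{t:chow}}
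\begin{theorem}
Any two points $x,y$ of an exact PI space are joined by a curve of length at most $Cd(x,y)$ that consists, up to a null set of parameters, of countably many segments of lines in the coordinate directions.
\end{theorem}
\addtocounter{theorem}{-1}
}

We next turn to the remainder in Cheeger's theorem. For Lipschitz functions the bound $o(r)$ cannot be improved even on $\R$, so it is natural to consider harmonic functions, in harmonic coordinates. These are differentiable almost everywhere \cite{gong-hajlasz}. There is no Bochner inequality or Schauder theory from which to obtain a rate. We show that the only possible obstruction to a H\"older rate is the presence of extra dimensions in the blow-ups.
{
\renewcommand{\thetheorem}{\ref{t:holder}}
\begin{theorem}
Let $X$ be a PI space with a $2$-Poincar\'e inequality and let $(U,\phi)$ be a harmonic chart of dimension $n$. Up to a null set, $U$ is the union of two sets. At almost every point $x$ of the first, any given harmonic function is differentiable with respect to $\phi$ with remainder $O(r^{1+\alpha(x)})$, where $\alpha(x)>0$. At every point of the second there is a tangent distribution, almost every member of which is exact of dimension greater than $n$.
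\end{theorem}
\addtocounter{theorem}{-1}
}
The second set is null if the Assouad dimension of $X$ is less than $n+1$, or if blow-ups have the same analytic dimension as $X$. It is also null when $X$ is itself a typical blow-up (Corollary \ref{c:holder}).

Bate and Li view their connectivity condition as a measurable form of H\"ormander's condition, in a setting without Lie brackets. Our last result is the corresponding form of Frobenius's theorem. It shows that an exact space which is not flat always reveals this by the second order.
{
\renewcommand{\thetheorem}{\ref{t:frobenius}}
\begin{theorem}
An exact space with a $2$-Poincar\'e inequality is a normed space if and only if every function in the domain of its Laplacian is approximated, in the $L^2$ mean and to order $o(r^2)$, by quadratic polynomials in the linear chart.
\end{theorem}
\addtocounter{theorem}{-1}
}

Several of the ideas we use come from elsewhere. Tangent distributions of measures in $\R^n$ are due to Furstenberg \cite{furstenberg} and Hochman \cite{hochman}, and Proposition \ref{p:palm} adapts one half of Hochman's quasi-Palm property. One exact blow-up can be found by iterating blow-ups until the dimension stops growing (compare \cite{schioppa}) and using the fact that tangents of tangents are tangents \cite{ledonne,gmr}. What Theorem \ref{t:exact} adds is that exactness and recurrence are typical, and recurrence is what gives the H\"older rate on blow-ups. Theorem \ref{t:chow} uses the auxiliary metrics of \cite[Section 3]{bate-li}. Improvement of flatness by compactness is classical, see for instance \cite{avellaneda-lin}. Here it is available only at some scales and on part of each ball, and we iterate it with a supermartingale. The end of the proof of Theorem \ref{t:frobenius} is modelled on Nelson's commutation theorem \cite{nelson} and the Stone--von Neumann theorem.

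These results fall short of a classification of blow-ups. We do not describe all exact spaces, the exponent $\alpha$ is not explicit, and the last two theorems require a Poincar\'e exponent at most $2$. We also do not resolve the main open problem to which one would like to apply such a theory, the rectifiability of $\mathsf{CD}(K,N)$ spaces. For that problem see \cite{mmr,mr}, where uniqueness of tangents is assumed.

The paper is organized as follows. Section \ref{s:prelim} collects the results that we quote. In Section \ref{s:exact} we prove that almost every blow-up is exact, and in Section \ref{s:chow} we connect points by lines. Section \ref{s:holder} contains the H\"older rate and Section \ref{s:frobenius} the characterization of normed spaces.

\section{Preliminaries}\label{s:prelim}

We write $C$ and $c$ for positive constants that depend only on the doubling and Poincar\'e constants and on the inner products chosen below. Any further dependence is shown by a subscript. The notation $A\lesssim B$ means $A\le CB$.

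\subsection{PI spaces and charts}
A \emph{PI space} is a complete metric space $(X,d)$ with more than one point and a doubling measure $\mu$ such that, for some $p<\infty$ and $\lambda\ge1$,
\[
\fint_{B(x,r)}|f-f_{B(x,r)}|\,d\mu\le Cr\left(\fint_{B(x,\lambda r)}(\Lip f)^p\,d\mu\right)^{1/p}
\]
for all balls and all Lipschitz $f$. Here $\Lip f$ is the pointwise Lipschitz constant. Applying this on chains of dyadic balls shows that, for Lipschitz $f$,
\begin{equation}\label{e:sob-lip}
\Lip f\le L\ \text{ a.e.}\quad\Longrightarrow\quad f\text{ is $CL$-Lipschitz.}
\end{equation}

A \emph{Cheeger chart} of dimension $n$ is a Borel set $U$ and a Lipschitz map $\psi\colon X\to\R^n$ with the following property. For every Lipschitz $f$ and almost every $x\in U$ there is a unique linear map $Df(x)$ such that
\[
f(z)-f(x)=Df(x)(\psi(z)-\psi(x))+o(d(x,z)).
\]
By \cite{cheeger}, a PI space is covered up to a null set by countably many Cheeger charts of dimension at most $C$. The dimension of a chart containing $x$ is well defined almost everywhere and is called the \emph{analytic dimension} at $x$. After subdividing, we may suppose that on each chart $\Lip(e\cdot\psi)$ is bounded below, uniformly over unit vectors $e$.

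\subsection{Blow-ups and linear charts}
The measure of a pointed space $(Y,d,\nu,y)$ will always be normalized so that $\int(1-d(y,\cdot))_+\,d\nu=1$. We abbreviate the space to $(Y,y)$. Let $S_t$ be the operation that multiplies distances by $e^t$ and renormalizes the measure.

Given a PI space $X$, let $\cM$ be the closure of $\{S_t(X,x):x\in X,\ t\ge0\}$ in the pointed measured Gromov--Hausdorff topology. This is a compact metrizable space, and its members are PI spaces with uniform constants and the same exponent \cite{cheeger,keith}. It is invariant under changes of base point, and $(S_t)_{t\ge0}$ is a continuous semiflow on it. Given a convergent sequence, we regard all the spaces as subsets of one proper metric space, in which the sets converge locally in the Hausdorff sense and the measures converge weakly.

The set $\Tan(X,x)$ of \emph{blow-ups} at $x$ consists of the limit points of $S_t(X,x)$ as $t\to\infty$. A \emph{tangent distribution} at $x$ is a weak limit of the probability measures
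\[
\frac1T\int_0^T\delta_{S_t(X,x)}\,dt
\]
along some sequence $T\to\infty$. Tangent distributions are invariant under $S_t$ and supported in $\Tan(X,x)$.

\begin{definition}
Let $E$ be an $n$-dimensional normed space and $\phi\colon Y\to E$. For a unit vector $v\in E$, a \emph{$v$-line} is a unit speed geodesic $\gamma\colon\R\to Y$ with $(\phi\circ\gamma)'\equiv v$. We call $\phi$ a \emph{linear chart} of dimension $n$ if the following hold.
\begin{enumerate}[(i)]
\item $\phi$ maps every closed ball $\overline B(y,r)$ onto $\overline B(\phi(y),r)$.
\item For every unit vector $v$ there is a measure $\bP_v$ on the $v$-lines such that
\[
\nu=\int\Hd^1\llcorner\gamma\ d\bP_v(\gamma).
\]
\end{enumerate}
We say that $Y$ is \emph{exact} of dimension $n$ if it has a linear chart $\phi$ of dimension $n$ such that $(Y,\phi)$ is a Cheeger chart.
\end{definition}

\begin{theorem}[Cheeger--Kleiner--Schioppa \cite{cks}]\label{t:cks}
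Let $(U,\psi)$ be a Cheeger chart of dimension $n$ in a PI space $X$. For almost every $x\in U$, every sequence $t_i\to\infty$ has a subsequence along which the spaces $S_{t_i}(X,x)$ and the maps $e^{t_i}(\psi-\psi(x))$ converge to a pointed space $Y$ and a linear chart of dimension $n$ on $Y$.
\end{theorem}

\subsection{Dyadic cubes}\label{s:cubes}
By Hyt\"onen and Kairema \cite{hk}, there are $\delta\in(0,1)$ and finitely many \emph{dyadic systems} in $X$ with the following properties. Each system is a nested sequence of countable Borel partitions of $X$, whose members are called cubes. A cube of generation $j$ contains a ball of radius $c\delta^j$ and has diameter at most $C\delta^j$. Every ball of radius at most $\delta^{j+2}$ lies in a cube of generation $j$ of one of the systems.

When a system is fixed, $Q_j(x)$ denotes the cube of generation $j$ containing $x$. We write $j(t)$ for the integer $j$ with $\delta^{j+1}<e^{-t}\le\delta^j$.

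\subsection{Harmonic functions}\label{s:harmonic}
Suppose that $p\le2$. Then $D$ extends to a closed operator on the Sobolev space $W^{1,2}(X)$, in which compactly supported Lipschitz functions are dense \cite{cheeger}. Fix any measurable inner product on the cotangent bundle for which $|Df|$ is uniformly comparable to $\Lip f$, and put
\[
\cE(u,v)=\int Du\cdot Dv\,d\mu .
\]
The Laplacian $\Delta$ is the self-adjoint operator with $\cE(u,v)=-\int v\,\Delta u\,d\mu$. A function $w\in W^{1,2}_{\rm loc}(\Omega)$ is \emph{harmonic} in the open set $\Omega$ if $\cE(w,v)=0$ for all $v$ with compact support in $\Omega$.

Harmonic functions are quasiminimizers of the energy. In particular they are continuous and satisfy the local boundedness and Caccioppoli estimates \cite{bb,ks}: if $r$ is small compared with $\diam X$ and $w$ is harmonic in $B(z,2r)$, then
\begin{equation}\label{e:moser}
\sup_{B(z,r)}|w|+r\left(\fint_{B(z,r)}|Dw|^2\,d\mu\right)^{1/2}\lesssim\fint_{B(z,2r)}|w|\,d\mu .
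\end{equation}
If $w$ is harmonic in $B(z,2\lambda r)$, the Poincar\'e inequality then gives
\begin{equation}\label{e:osc}
\osc_{B(z,r)}w\lesssim r\left(\fint_{B(z,2\lambda r)}|Dw|^2\,d\mu\right)^{1/2}.
\end{equation}

\section{Almost every blow-up is exact}\label{s:exact}

The main step is to show that a property which holds at the base point of almost every blow-up also holds at almost all of its other points. For $R\in\N$ and a Borel function $F\colon\cM\to[0,1]$, define
\[
M_RF(Y,y)=\int F(Y,z)\left(1-\frac{d(y,z)}R\right)_+d\nu(z).
\]
If $F$ is continuous then so is $M_RF$.

\begin{proposition}\label{p:palm}
For almost every $x\in X$, every tangent distribution $P$ at $x$ satisfies
\begin{equation}\label{e:palm}
\int M_RF\,dP\le C_R\int F\,dP
\end{equation}
for all $R\in\N$ and all Borel $F\colon\cM\to[0,1]$.
\end{proposition}

\begin{proof}
Each side of \eqref{e:palm} is the integral of $F$ against a finite Borel measure on $\cM$. It therefore suffices to treat a countable dense set of continuous functions, and so we may fix one continuous $F$ and one $R$.

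The sets $I_j=\{t:j(t)=j\}$ are consecutive intervals of equal length. For $j\ge0$ put
\[
F_j(x)=\int_{I_j}F(S_t(X,x))\,dt,\qquad G_j(x)=\int_{I_j}M_RF(S_t(X,x))\,dt .
\]
Let $E^s_j$ denote averaging over the cubes of generation $j$ in the dyadic system $s$. There is an $m_0$, depending on $R$, such that $B(x,R\delta^j)$ lies in a cube of generation $j-m_0$ of some system. That cube contains $x$ and has measure at most $C_R\,\mu(B(x,\delta^{j+1}/2))$. Hence
\begin{equation}\label{e:GF}
G_j\le C_R\sum_sE^s_{j-m_0}F_j .
\end{equation}

We claim that for each system $s$,
\begin{equation}\label{e:lln}
\lim_{J\to\infty}\frac1J\sum_{j<J}\left(F_j-E^s_{j-m_0}F_j\right)=0\qquad\text{almost everywhere.}
\end{equation}
Let $\epsilon>0$. By compactness of $\cM$, the spaces $S_t(X,x)$ and $S_t(X,x')$ are uniformly close when $e^td(x,x')$ is small. So there is an $m$ such that $|F_j-E^s_{j+m}F_j|\le\epsilon$ for all $j$. Now consider the uniformly bounded functions
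\[
E^s_{j+m}F_j-E^s_{j-m_0}F_j
\]
on a fixed cube of generation $-m_0$. When $j$ runs through a residue class modulo $m+m_0$, they form a martingale difference sequence. By the strong law of large numbers their averages tend to zero almost everywhere. Letting $\epsilon\to0$ proves \eqref{e:lln}.

At a point where \eqref{e:lln} holds for every $s$, inequality \eqref{e:GF} gives
\[
\limsup_{J\to\infty}\frac1J\sum_{j<J}(G_j-C_RF_j)\le0,
\]
with a larger $C_R$. This implies \eqref{e:palm} for every tangent distribution at that point.
\end{proof}

\begin{definition}
A pointed space $\omega\in\cM$ is \emph{recurrent} if, for every neighbourhood $\cU$ of $\omega$, the set $\{t\ge0:S_t\omega\in\cU\}$ has positive lower density. A space $Y$ is \emph{recurrent} if $(Y,y)$ is recurrent for almost every $y\in Y$.
\end{definition}

If $(Y,y)$ is recurrent then $(Y,y)\in\Tan(Y,y)$. Moreover, $(Y,y)$ lies in the support of every tangent distribution of $Y$ at $y$.

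\begin{lemma}\label{l:linear}
Let $\phi$ be a linear chart of dimension $n$ on a PI space $Y$. Then the analytic dimension of $Y$ is at least $n$ almost everywhere. If it equals $n$ almost everywhere, then $(Y,\phi)$ is a Cheeger chart. In that case, for every Lipschitz $f$,
\[
\Lip f=\|Df\|_*\quad\text{almost everywhere.}
\]
If in addition $f$ has compact support, then
\begin{equation}\label{e:divfree}
\int Df(v)\,d\nu=0\qquad\text{for all }v\in E.
\end{equation}
\end{lemma}

\begin{proof}
Since $\phi$ maps balls onto balls, $\Lip(\ell\circ\phi)\equiv\|\ell\|_*$ for all $\ell\in E^*$. Thus, in any Cheeger chart, the linear map $\ell\mapsto D(\ell\circ\phi)(y)$ is injective for almost every $y$. This gives the lower bound on the dimension. If the dimensions agree then the map is bijective, so $\phi$ may be used as the chart. At a point of differentiability, $\Lip f(y)=\Lip(Df(y)\circ\phi)(y)=\|Df(y)\|_*$.

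Let $v$ be a unit vector. Along $\bP_v$-almost every line $\gamma$ we have $(f\circ\gamma)'=Df(\gamma)(v)$ almost everywhere. If $f$ has compact support then so does $f\circ\gamma$. Integrating over $\gamma$ gives \eqref{e:divfree}.
\end{proof}

\begin{lemma}\label{l:recurrent-exact}
Every recurrent PI space is exact.
\end{lemma}

\begin{proof}
Let $n$ be the essential supremum of the analytic dimension of $Y$. Choose a point $y$ in a chart of dimension $n$ such that $(Y,y)$ is recurrent and the conclusion of Theorem \ref{t:cks} holds at $y$. Apply that theorem to a sequence with $S_{t_i}(Y,y)\to(Y,y)$. We obtain a linear chart of dimension $n$ on $Y$ itself. By Lemma \ref{l:linear}, the analytic dimension equals $n$ almost everywhere and this linear chart is a Cheeger chart.
\end{proof}

\begin{theorem}\label{t:exact}
Let $X$ be a PI space. For almost every $x\in X$ and every tangent distribution $P$ at $x$, $P$-almost every blow-up is a recurrent space. In particular it is exact, and is its own blow-up at almost all of its points.
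\end{theorem}

\begin{proof}
Let $x$ satisfy the conclusion of Proposition \ref{p:palm}. For any open $\cU\subset\cM$, Birkhoff's theorem shows that $P$-almost every $\omega\in\cU$ returns to $\cU$ with positive density. Applying this to a countable base, we see that the Borel set of recurrent pointed spaces has full measure.

Let $F$ be the indicator function of the complement of this set. By \eqref{e:palm}, for $P$-almost every $(Y,y)$ we have $M_RF(Y,y)=0$ for all $R$. This says that $(Y,z)$ is recurrent for almost every $z\in Y$. Lemma \ref{l:recurrent-exact} completes the proof.
\end{proof}

\begin{remark}
It follows that, for almost every $x$ and every open $\cU\subset\cM$ containing the exact spaces, the set $\{t:S_t(X,x)\in\cU\}$ has density one. Indeed, otherwise some tangent distribution would give positive measure to the closed set $\cM\setminus\cU$.
\end{remark}

\section{Connecting points by lines}\label{s:chow}

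Let $Y$ be an exact PI space with linear chart $\phi\colon Y\to E$. Fix an Auerbach basis $e_1,\dots,e_n$ of $E$. Then the $e_i$ are unit vectors and $\|\ell\|_*\le\sum_i|\ell(e_i)|$ for all $\ell\in E^*$. For each $i$ let $\Gamma_i$ be any set of $e_i$-lines of full $\bP_{e_i}$ measure.

By a \emph{segment} we mean a compact subarc, traversed in either direction, of a line in $\bigcup_i\Gamma_i$. A \emph{chain} from $x$ to $y$ is a finite, possibly empty, sequence of segments. Its \emph{gaps} are the jumps from $x$ to the start of the first segment, from the end of each segment to the start of the next, and from the end of the last segment to $y$. The size of a gap is the distance between its endpoints.

\begin{lemma}\label{l:chain}
There is a constant $C_0$ such that any $x,y\in Y$ are joined by a chain whose segments have total length at most $C_0d(x,y)$ and whose gaps have total size at most $d(x,y)/2$.
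\end{lemma}

\begin{proof}
For $\Lambda\ge1$, let $\rho(x,y)$ be the infimum over all chains from $x$ to $y$ of
\[
(\text{total length of the segments})+\Lambda\,(\text{total size of the gaps}).
\]
Then $\rho$ is a metric and $d\le\rho\le\Lambda d$. Fix $x$. The Lipschitz function $f=\rho(x,\cdot)$ is $1$-Lipschitz along every line in $\Gamma_i$, so $|Df(e_i)|\le1$ almost everywhere. By Lemma \ref{l:linear}, $\Lip f\le n$ almost everywhere.

Now \eqref{e:sob-lip} shows that $\rho(x,y)<C_0d(x,y)$ for $x\ne y$, where $C_0\ge1$ does not depend on $\Lambda$. Take $\Lambda=2C_0$.
\end{proof}

\begin{theorem}\label{t:chow}
Any two points $x,y$ of an exact PI space are joined by a $1$-Lipschitz curve $\gamma\colon[0,L]\to Y$ with $L\le Cd(x,y)$ and the following property. There are countably many disjoint open subintervals of $[0,L]$, of total length $L$, on each of which $\gamma$ parametrizes a segment by arc length.
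\end{theorem}

\begin{proof}
Start from a chain given by Lemma \ref{l:chain}. Apply the lemma to each of its gaps, then to each of the new gaps, and so on. After $k$ steps the gaps have total size at most $2^{-k}d(x,y)$. We obtain a linearly ordered countable family of segments of total length $L\le2C_0d(x,y)$. Place intervals of the corresponding lengths in $[0,L]$, in the same order, and let $\gamma$ parametrize the segments on these intervals.

Take two points on the segments. By the triangle inequality at step $k$, their distance is at most the total length of the segments between them plus $2^{-k}d(x,y)$. Letting $k\to\infty$ shows that $\gamma$ is $1$-Lipschitz. The same argument applies when one of the points is $x$ or $y$. Since $Y$ is complete, $\gamma$ extends to a curve on $[0,L]$ from $x$ to $y$.
\end{proof}

\section{Stable dimension implies a H\"older rate}\label{s:holder}

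In this section $X$ is a PI space with $p\le2$, with an inner product as in Section \ref{s:harmonic}. Let $\Omega\subset X$ be open and let $\phi\colon\Omega\to\R^n$ have harmonic components. Let $U\subset\Omega$ be the set of points at which the analytic dimension is $n$ and $D\phi$ has rank $n$. We call $(U,\phi)$ a \emph{harmonic chart}.

\begin{remark}
Countably many harmonic charts cover almost all of $X$. Indeed, $\dom\Delta$ is dense in $W^{1,2}$, so almost every $x$ of analytic dimension $n$ is a Lebesgue point of $Dv$ and of $|\Delta v|^2$ for some $v\in(\dom\Delta)^n$ with $Dv(x)$ of rank $n$. The harmonic function $\phi$ with the boundary values of $v$ on $B=B(x,r)$ satisfies
\[
\int_B|D(\phi-v)|^2\,d\mu\lesssim r^2\int_B|\Delta v|^2\,d\mu .
\]
For small $r$ it follows that $D\phi$ has rank $n$ on most of $B$.
\end{remark}

Call $x\in U$ \emph{typical} if the following three conditions hold. First, $x$ satisfies the conclusion of Theorem \ref{t:exact}. Second, it satisfies the conclusion of Theorem \ref{t:cks} for some Cheeger chart $\psi$ of dimension $n$. Third, there is an invertible matrix $M$ such that
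\begin{equation}\label{e:typical}
\lim_{r\to0}\fint_{B(x,r)}|D(\phi-M\psi)|^2\,d\mu=0,
\qquad
c_x|e|^2\le\fint_{B(x,r)}|D(e\cdot\phi)|^2\,d\mu\le C_x|e|^2
\end{equation}
for all $e\in\R^n$ and all small $r$. By the Lebesgue differentiation theorem, almost every point of $U$ is typical.

Fix a dyadic system. Let $Q$ be a cube whose closure lies in $\Omega$ and let $u$ be harmonic near the closure of $Q$. We measure the distance of $u$ from the linear functions of $\phi$ by
\[
V_u(Q)=\min_{a\in\R^n}\fint_Q|D(u-a\cdot\phi)|^2\,d\mu .
\]
The minimizer for $Q$ is a competitor for each of its descendants. Hence $V_u(Q_j(\cdot))$ is a supermartingale in $j$, and by Jensen's inequality so is its square root.

Let $c_1>0$ be the constant fixed in the proof of the next lemma. A cube $Q$ of generation $j$ is \emph{$K$-good} if every such $u$ satisfies
\begin{equation}\label{e:good}
\sum_{Q'}\frac{\mu(Q')}{\mu(Q)}\,V_u(Q')^{1/2}\le(1-c_1)\,V_u(Q)^{1/2},
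\end{equation}
where the sum is over the cubes $Q'\subset Q$ of generation $j+K$. By the supermartingale property, a $K$-good cube is $K'$-good for all $K'\ge K$.

\begin{lemma}\label{l:good}
Let $x$ be typical and suppose that $Y\in\Tan(X,x)$ has analytic dimension $n$ almost everywhere. Then there are $K$, $t_0$ and a neighbourhood $\cU$ of $Y$ such that $Q_{j(t)}(x)$ is $K$-good whenever $t>t_0$ and $S_t(X,x)\in\cU$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $t_i\to\infty$ with $S_{t_i}(X,x)\to Y$ such that $Q_i:=Q_{j(t_i)}(x)$ is not $i$-good. Let $u_i$ violate \eqref{e:good} with $K=i$.

We work in the rescaled space $S_{t_i}(X,x)$, with measure $\mu_i$. We multiply $u_i$, $\phi$ and $\psi-\psi(x)$ by $e^{t_i}$, so that norms of differentials are unchanged, and call the last two functions $\phi_i$ and $\psi_i$. After subtracting a linear function of $\phi_i$ from $u_i$ and multiplying by a constant, we may suppose that
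\begin{equation}\label{e:normal}
\fint_{Q_i}|Du_i|^2\,d\mu_i=V_{u_i}(Q_i)=1 .
\end{equation}

The cube $Q_i$ has bounded diameter and contains a ball $B(z_i,20\lambda s)$, where $s\ge c$ does not depend on $i$. Let $B_i=B(z_i,s)$, and let $A_i$ be the set of $z\in B_i$ such that
\[
\fint_{B(z,\rho)}|Du_i|^2\,d\mu_i\le\Lambda^2\qquad\text{for all }\rho\le10\lambda s .
\]
By \eqref{e:normal} and the maximal inequality, we may fix $\Lambda\le C$ so that $\mu_i(A_i)\ge\mu_i(B_i)/2\ge c$. By \eqref{e:osc},
\[
|u_i(w)-u_i(z)|\lesssim d(w,z)\qquad\text{for } z\in A_i,\ w\in3B_i .
\]
Hence $u_i|_{A_i}$ has a $C$-Lipschitz extension $f_i$, and
\begin{equation}\label{e:ui-fi}
|u_i-f_i|\lesssim\dist(\cdot,A_i)\qquad\text{on }3B_i .
\end{equation}

Subtract constants from $u_i$ and $f_i$ and pass to a subsequence. We may then suppose that $f_i$ converges to a $C$-Lipschitz function $f$ on $Y$, and that $\overline{A_i}$ converges in the Hausdorff sense to a compact set $A\subset Y$. Weak convergence of the measures gives $\nu(A)\ge c$. By Theorem \ref{t:cks} we may also suppose that $\psi_i$ converges to a linear chart $\widehat\psi$ of dimension $n$. By Lemma \ref{l:linear} and the hypothesis on $Y$, the function $f$ is differentiable almost everywhere with respect to $\widehat\psi$.

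Let $\eta>0$. Since $\nu$ is doubling, $\dist(w,A)=o(d(w,z))$ as $w\to z$ at every density point $z$ of $A$. By Egorov's theorem there are a compact set $A'\subset A$ with $\nu(A')\ge\nu(A)/2$ and a radius $\rho\in(0,s/4)$ with the following property. For every $z\in A'$ there is an affine function $\ell_z$, with linear part of norm at most $C$, such that
\[
|f-\ell_z\circ\widehat\psi|+\dist(\cdot,A)\le\eta\rho\qquad\text{on }B(z,4\rho).
\]
Let $N_i$ be the set of points of the $i$th space at distance less than $\rho/2$ from $A'$. For large $i$ we have $N_i\subset Q_i$ and $\mu_i(N_i)\ge c_0\mu_i(Q_i)$, where $c_0>0$ is a structural constant. In particular $c_0$ does not depend on $\eta$.

Let $z'\in N_i$ be within $\rho/2$ of $z\in A'$. For large $i$, uniformly in $z'$, \eqref{e:ui-fi} gives
\[
|u_i-\ell_z\circ\psi_i|\lesssim\eta\rho\qquad\text{on }B(z',2\rho).
\]
By \eqref{e:typical} and the Poincar\'e inequality, $\psi_i-M^{-1}\phi_i$ tends to zero in $L^1$ on bounded sets, modulo constants. Thus, for large $i$, there are $a\in\R^n$ and $b\in\R$ with
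\[
\fint_{B(z',2\rho)}|u_i-a\cdot\phi_i-b|\,d\mu_i\lesssim\eta\rho .
\]
The function $u_i-a\cdot\phi_i-b$ is harmonic, so \eqref{e:moser} gives
\begin{equation}\label{e:small}
\fint_{B(z',\rho)}|D(u_i-a\cdot\phi_i)|^2\,d\mu_i\lesssim\eta^2 .
\end{equation}

Choose $k$, depending on $\rho$ but not on $i$, so that the cubes of generation $j(t_i)+k$ have diameter less than $\rho$ and contain balls of radius $c\rho$. By \eqref{e:small}, those that meet $N_i$ satisfy $V_{u_i}^{1/2}\le C\eta$. The remaining cubes of this generation in $Q_i$ have total relative measure at most $1-c_0$. Applying the Cauchy--Schwarz inequality and \eqref{e:normal} to them, we obtain
\[
\sum_{Q'}\frac{\mu(Q')}{\mu(Q_i)}\,V_{u_i}(Q')^{1/2}\le C\eta+(1-c_0)^{1/2}\le C\eta+1-\frac{c_0}2 .
\]
Set $c_1=c_0/4$ and take $\eta$ with $C\eta\le c_1$. Then $u_i$ satisfies \eqref{e:good} with $K=k$, and hence with $K=i$ once $i\ge k$. This is a contradiction.
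\end{proof}

\begin{lemma}\label{l:density}
Let $x$ be typical. Suppose that the support of every tangent distribution at $x$ contains a space of analytic dimension $n$ almost everywhere. Then, for some $K$, the set of $j$ for which $Q_j(x)$ is $K$-good has positive lower density.
\end{lemma}

\begin{proof}
Otherwise there are $T_K\to\infty$ such that
\begin{equation}\label{e:fewgood}
|\{t\le T_K:Q_{j(t)}(x)\text{ is $K$-good}\}|\le T_K/K .
\end{equation}
A subsequence of $(T_K)$ defines a tangent distribution $P$. Choose a space $Y$ of analytic dimension $n$ in its support, and let $K_0$ and the open set $\cU$ be given by Lemma \ref{l:good}. Then $P(\cU)>0$. Along the subsequence, the proportion of $t\le T_K$ with $S_t(X,x)\in\cU$ is therefore bounded below. For all such $t>t_0$ the cube $Q_{j(t)}(x)$ is $K$-good when $K\ge K_0$. This contradicts \eqref{e:fewgood}.
\end{proof}

Let $U_{\rm reg}$ be the set of typical points at which the conclusion of Lemma \ref{l:density} holds in each of the finitely many dyadic systems. Let $U_{\rm jump}$ be the set of the remaining typical points.

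\begin{theorem}\label{t:holder}
Let $X$ be a PI space with $p\le2$ and let $(U,\phi)$ be a harmonic chart of dimension $n$. Then $U=U_{\rm reg}\cup U_{\rm jump}$ up to a null set, and the following hold.
\begin{enumerate}[(a)]
\item There is a function $\alpha\colon U_{\rm reg}\to(0,\infty)$ with the following property. If $u$ is harmonic in an open set $\Omega'\subset\Omega$, then for almost every $x\in U_{\rm reg}\cap\Omega'$ there is an $a\in\R^n$ such that
\[
u(z)=u(x)+a\cdot(\phi(z)-\phi(x))+O\big(d(x,z)^{1+\alpha(x)}\big).
\]
\item At every $x\in U_{\rm jump}$ there is a tangent distribution $P$ whose support contains no space of analytic dimension $n$ almost everywhere. Moreover, $P$-almost every blow-up is exact of dimension greater than $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion of (b) is Lemma \ref{l:density}. By Theorem \ref{t:exact}, $P$-almost every blow-up is exact. Its dimension is at least $n$ by Theorem \ref{t:cks} and Lemma \ref{l:linear}, and it cannot equal $n$.

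We now prove (a). Fix a dyadic system, a cube $Q_0$ with closure in $\Omega'$, an integer $K$ and a residue class modulo $K$. Consider only the generations $j$ in this class that are finer than $Q_0$. For $x\in Q_0$, let $N_j(x)$ be the number of these generations $j'<j$ for which $Q_{j'}(x)$ is $K$-good. By \eqref{e:good},
\[
(1-c_1)^{-N_j(x)}\,V_u(Q_j(x))^{1/2}
\]
is a nonnegative supermartingale. It is therefore bounded in $j$ for almost every $x$. We discard the null sets arising from all of the countably many choices just made.

Let $x\in U_{\rm reg}\cap\Omega'$. Choose $K$ and $\kappa>0$, independently of $u$, so that in each system the $K$-good generations at $x$ have lower density greater than $\kappa$. Let $j$ be large. Some residue class contains at least $\kappa j/K$ of the $K$-good generations up to $j$. Let $j'\in(j-K,j]$ belong to that class. By doubling, $V_u(Q_j(x))\le C_KV_u(Q_{j'}(x))$. Hence
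\[
V_u(Q_j(x))^{1/2}\le C_{x,u}(1-c_1)^{\kappa j/K}=C_{x,u}\,\delta^{\alpha j},
\]
where the equality defines $\alpha=\alpha(x)>0$.

Every small ball $B(x,r)$ lies in a cube of comparable size in one of the systems. So there are vectors $a_r\in\R^n$ with
\[
\fint_{B(x,r)}|D(u-a_r\cdot\phi)|^2\,d\mu\le C_{x,u}\,r^{2\alpha}.
\]
By \eqref{e:typical}, $|a_r-a_{r'}|\le C_{x,u}r^\alpha$ for $r/2\le r'\le r$. Thus $a_r$ converges to some $a$, and $|a_r-a|\le C_{x,u}r^\alpha$. Using \eqref{e:typical} again, we may replace $a_r$ by $a$ in the last display. Applying \eqref{e:osc} to $u-a\cdot\phi$ gives (a).
\end{proof}

\begin{corollary}\label{c:holder}
The set $U_{\rm jump}$ is null in each of the following cases.
\begin{enumerate}[(i)]
\item The Assouad dimension of $X$ is less than $n+1$.
\item At almost every point of $U$, every blow-up has analytic dimension $n$.
\item $X$ is recurrent.
\end{enumerate}
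In particular, on almost every blow-up of a PI space with $p\le2$, every harmonic function is almost everywhere differentiable with a H\"older rate with respect to the linear chart.
\end{corollary}

\begin{proof}
A linear chart is $1$-Lipschitz and maps balls onto balls, so its dimension is at most the Assouad dimension of its domain. The latter does not increase under blow-up, which gives (i). Case (ii) is immediate from Theorem \ref{t:holder}(b). In case (iii), $X$ has constant analytic dimension by Lemma \ref{l:recurrent-exact}. For almost every $x$, the space $(X,x)$ lies in the support of every tangent distribution at $x$, so (b) cannot occur.

For the last statement, equip an exact space with a constant inner product on $E^*$. By \eqref{e:divfree} the components of the linear chart are harmonic. Now apply Theorem \ref{t:exact} and case (iii).
\end{proof}

\section{Second order differentiability characterizes normed spaces}\label{s:frobenius}

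Throughout this section $Y$ is an exact PI space with $p\le2$ and linear chart $\phi\colon Y\to\R^n$. We use the Euclidean inner product on covectors and write $Du=(X_1u,\dots,X_nu)$. Norms and inner products of functions are those of $L^2(\nu)$. By \eqref{e:divfree}, the Leibniz rule and density,
\begin{equation}\label{e:skew}
\langle X_ju,v\rangle=-\langle u,X_jv\rangle\qquad\text{for }u,v\in W^{1,2}.
\end{equation}
For a smooth function $P$ on $\R^n$ we have $D(P\circ\phi)=(\nabla P)\circ\phi$. By \eqref{e:skew} it follows that $\Delta(P\circ\phi)=(\Delta P)\circ\phi$ in the weak sense.

Since $\phi$ maps balls onto balls and $\nu$ is doubling, polynomials of degree at most $2$ satisfy
\begin{equation}\label{e:poly}
\sup_{B(z,r)}\left(r\,|\nabla P|\circ\phi+r^2|\nabla^2P|\right)\lesssim\left(\fint_{B(z,r)}|P\circ\phi|^2\,d\nu\right)^{1/2}.
\end{equation}
Indeed, there is a ball of radius $cr$ in $B(z,r)$ on which $|P\circ\phi|$ is comparable to the supremum of $|P|$ on $B(\phi(z),r)$.

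We measure second order approximation by
\[
\beta_u(r)^2=\int_Y\ \inf_{\deg P\le2}\ \fint_{B(z,r)}|u-P\circ\phi|^2\,d\nu\ d\nu(z),
\]
and consider the condition
\begin{equation}\label{e:taylor}
\liminf_{r\to0}\frac{\beta_u(r)}{r^2}=0\qquad\text{for every }u\in\dom\Delta .
\end{equation}
We first show that \eqref{e:taylor} makes the derivations $X_j$ commute.

\begin{lemma}\label{l:commute}
Suppose that \eqref{e:taylor} holds. Then for every $u\in\dom\Delta$ we have $X_ju\in W^{1,2}$ and $X_jX_ku=X_kX_ju$. Moreover,
\begin{equation}\label{e:intertwine}
\cE(X_ju,v)=\langle\Delta u,X_jv\rangle\qquad\text{for all }v\in W^{1,2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $u\in\dom\Delta$ and $r>0$, and put $\epsilon=\beta_u(r)/r^2$ and $s=r/5$. Let $B_i$ be the balls of radius $s$ centred on a maximal $s/2$-separated set. Let $\chi_i$ be a subordinate partition of unity with $|D\chi_i|\lesssim1/s$. Choose a polynomial $P_i$ of degree at most $2$ that minimizes the $L^2(4B_i)$ norm of $w_i=u-P_i\circ\phi$, and set
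\[
\epsilon_i=\frac1{s^2}\left(\fint_{4B_i}|w_i|^2\,d\nu\right)^{1/2},\qquad
d_i=\left(\fint_{4B_i}|\Delta u|^2\,d\nu\right)^{1/2}.
\]
We have $4B_i\subset B(z,r)$ for all $z\in B_i$, and the balls $4B_i$ have bounded overlap. Therefore
\begin{equation}\label{e:sums}
\sum_i\epsilon_i^2\,\nu(B_i)\lesssim\epsilon^2,\qquad\sum_id_i^2\,\nu(B_i)\lesssim\|\Delta u\|^2 .
\end{equation}

Let $\tau_i$ be the constant $\Delta P_i$, so that $\Delta w_i=\Delta u-\tau_i$. Test this equation with $\zeta^2w_i$, where $\zeta$ is a cutoff function equal to $1$ on $2B_i$ and supported in $4B_i$. This gives
\[
\fint_{2B_i}|Dw_i|^2\,d\nu\lesssim s^2\epsilon_i^2+s^2\epsilon_i(d_i+|\tau_i|).
\]
Testing instead with a cutoff function equal to $1$ on $B_i$ and supported in $2B_i$ gives
\[
|\tau_i|\lesssim d_i+\frac1s\left(\fint_{2B_i}|Dw_i|^2\,d\nu\right)^{1/2}.
\]
Combining the two and using Young's inequality, we get
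\begin{equation}\label{e:tau}
|\tau_i|\lesssim d_i+\epsilon_i,\qquad\fint_{B_i}|Dw_i|^2\,d\nu\lesssim s^2(d_i+\epsilon_i)^2 .
\end{equation}

Define $g=\sum_i\chi_i\,(\nabla P_i)\circ\phi$. By \eqref{e:sums} and \eqref{e:tau},
\[
\|g-Du\|\lesssim s(\|\Delta u\|+\epsilon).
\]
We have $Dg=H+R$, where
\[
H=\sum_i\chi_i\nabla^2P_i,\qquad R=\sum_i\big((\nabla P_i)\circ\phi\big)\otimes D\chi_i .
\]
The matrix $H$ is symmetric. It lies in $L^2$ by \eqref{e:poly}, and $\|\tr H\|\lesssim\|\Delta u\|+\epsilon$ by \eqref{e:tau}. Since $\sum_iD\chi_i=0$, on $B_k$ we may replace $P_i$ by $P_i-P_k$ in the formula for $R$. If $B_i$ meets $B_k$, then \eqref{e:poly} gives $|\nabla(P_i-P_k)|\circ\phi\lesssim s(\epsilon_i+\epsilon_k)$ on $B_k$. Hence $\|R\|\lesssim\epsilon$. In particular $g\in W^{1,2}$.

Now let $r\to0$ along a sequence for which $\epsilon\to0$. Then $g\to Du$ in $L^2$, and the antisymmetric part of $Dg$ tends to zero in $L^2$. For $v\in W^{1,2}$, \eqref{e:skew} gives
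\begin{equation}\label{e:J}
\langle X_ju,X_kv\rangle-\langle X_ku,X_jv\rangle=\lim\,\langle X_jg_k-X_kg_j,v\rangle=0 .
\end{equation}
Since $\dom\Delta$ is dense in $W^{1,2}$, the left side of \eqref{e:J} vanishes for all $u,v\in W^{1,2}$.

Applying this to the components of $g$, we obtain $\sum_{j,k}\langle X_jg_k,X_kg_j\rangle=\|\tr Dg\|^2$. Therefore
\[
\|Dg\|^2=\|\tr Dg\|^2+\frac12\sum_{j,k}\|X_jg_k-X_kg_j\|^2\lesssim\|\Delta u\|^2+\epsilon^2 .
\]
By weak compactness, $Du\in W^{1,2}$. The identity $X_jX_ku=X_kX_ju$ now follows from \eqref{e:J} and \eqref{e:skew}. Also $\Delta u=\sum_kX_kX_ku$ by \eqref{e:skew}. Finally, applying \eqref{e:J} with $X_ku$ in place of $u$,
\[
\cE(X_ju,v)=\sum_k\langle X_jX_ku,X_kv\rangle=\sum_k\langle X_kX_ku,X_jv\rangle=\langle\Delta u,X_jv\rangle .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:functions}
If \eqref{e:taylor} holds, then every $f\in L^2(\nu)$ agrees almost everywhere with a Borel function of $\phi$.
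\end{lemma}

\begin{proof}
Let $G=(1-\Delta)^{-1}$. If $f\in W^{1,2}$ and $u=Gf$, then $\Delta u=u-f\in W^{1,2}$. By \eqref{e:intertwine} and \eqref{e:skew}, $X_ju\in\dom\Delta$ and $\Delta X_ju=X_j\Delta u$. In other words, $X_jGf=GX_jf$.

It follows that the bounded operator $X_jG$ commutes with $G$, and hence with the spectral projections of $\Delta$. Let $L_m$ be the spectral subspace of $\Delta$ for the interval $[-m,0]$. It is invariant under each $X_j$. By Lemma \ref{l:commute}, the restrictions of the $X_j$ to $L_m$ are bounded, commuting operators. The union of the $L_m$ is dense in $L^2$, and the functions of $\phi$ form a closed subspace. So it suffices to treat $f\in L_m$.

For $a\in\R^n$ put $f_a=\exp(\sum_ja_jX_j)f$. This depends smoothly on $a$, with values in $W^{1,2}$, and $\partial_{a_j}f_a=X_jf_a$. Let $\theta\in C_c^\infty(\R^n)$ be nonnegative with integral $1$. For $b\in\R^n$ define
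\[
h_b=\int_{\R^n}\theta(\phi+a-b)\,f_a\,da .
\]
On a bounded subset of $Y$ only a bounded set of $a$ contributes. Thus $h_b\in W^{1,2}_{\rm loc}$, and
\[
X_jh_b=\int_{\R^n}\partial_{a_j}\big[\theta(\phi+a-b)\,f_a\big]\,da=0 .
\]
By the Poincar\'e inequality, $h_b$ is almost everywhere equal to a constant $c(b)$, which depends continuously on $b$. Multiply by $\theta(\phi-b)$ and integrate in $b$. By Fubini's theorem,
\[
\int_{\R^n}k(a)\,f_a\,da=\int_{\R^n}c(b)\,\theta(\phi-b)\,db,\qquad\text{where }k(a)=\int_{\R^n}\theta(b+a)\,\theta(b)\,db .
\]
The right side is a function of $\phi$. The left side converges to $f$ in $L^2$ as the support of $\theta$ shrinks to the origin.
\end{proof}

\begin{theorem}\label{t:frobenius}
Let $Y$ be an exact PI space with $p\le2$. Then \eqref{e:taylor} holds if and only if the linear chart is an isometry onto a normed space and carries $\nu$ to a multiple of Lebesgue measure. In that case the lower limit in \eqref{e:taylor} is a limit.
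\end{theorem}

\begin{proof}
In a normed space, $\dom\Delta=W^{2,2}(\R^n)$ and $\beta_u(r)\lesssim r^2\|\nabla^2u\|$. Since $\beta_u(r)=O(r^3)$ for $u\in C_c^\infty$, density gives $\beta_u(r)=o(r^2)$ for all $u\in\dom\Delta$.

Conversely, suppose that \eqref{e:taylor} holds. We first prove the following claim. If $A\subset\R^n$ is Borel and $\phi(z)\in A$ for almost every $z\in B(x,r)$, then $A$ contains Lebesgue almost every point of a neighbourhood of $\phi(x)$.

Let $e_1,\dots,e_n$ be a basis of unit vectors and put $\sigma=r/2n$. Set $A_0=A$ and
\[
A_i=\{a\in\R^n:a+te_i\in A_{i-1}\text{ for almost every }|t|<\sigma\}.
\]
Suppose that $\phi(z)\in A_{i-1}$ for almost every $z\in B(x,r-(i-1)\sigma)$. Then $\bP_{e_i}$-almost every line meets the exceptional set in a set of length zero. Every point $z\in B(x,r-i\sigma)$ on such a line has $\phi(z)\in A_i$, and so this holds for almost every $z\in B(x,r-i\sigma)$. By induction, $\phi(z)\in A_n$ for almost every $z\in B(x,r/2)$. For such $z$, Fubini's theorem shows that $A$ contains almost every point of the parallelepiped
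\[
\Big\{\phi(z)+\sum_it_ie_i:|t_i|<\sigma\Big\}.
\]
Choosing $z$ close to $x$ proves the claim.

Now suppose that $\phi(x)=\phi(x')$ for some $x\neq x'$, and let $r=d(x,x')/2$. By Lemma \ref{l:functions} there is a Borel set $A$ such that $\mathbf 1_{B(x,r)}=\mathbf 1_A\circ\phi$ almost everywhere. Apply the claim to $A$ at $x$ and to its complement at $x'$. Both sets then have full measure near $\phi(x)$, which is impossible.

Thus $\phi$ is injective. Since it maps each closed ball onto the closed ball of the same radius, it is a surjective isometry. By \eqref{e:divfree}, all distributional derivatives of $\phi_\#\nu$ vanish, so $\phi_\#\nu$ is a multiple of Lebesgue measure.
\end{proof}

\begin{remark}
Combining Theorems \ref{t:exact} and \ref{t:frobenius} with Corollary \ref{c:holder} gives the following picture for a PI space with $p\le2$. At almost every point and almost every scale, the blow-up has a global linear chart in which harmonic functions are almost everywhere differentiable to some order greater than $1$. Either the blow-up is a normed space, or some $u\in\dom\Delta$ satisfies $\beta_u(r)\ge c_ur^2$ for all small $r$. In the Heisenberg group the second alternative is caused by the vertical coordinate, that is, by a nonzero bracket. Condition \eqref{e:taylor} plays the role of involutivity in spaces where no bracket is available.
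\end{remark}

\end{document}
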